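# The exact number of joints in three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximum number of joints formed by $N$ lines in $\mathbb R^3$ for every sufficiently large $N$. If $N=\binom M2+t$ with $0\le t<M$, the maximum is $\binom M3+\binom t2$. We also prove a stability theorem: in a nearly extremal configuration, almost all lines are pairwise intersections of $(1+o(1))\sqrt{2N}$ planes. The formula fails for $N=8$, and its analogue fails for infinitely many $N$ in every dimension $d\ge4$.

## 1. Introduction

A *joint* of a set of lines in three-space is a point lying on three non-coplanar lines of the set. Chazelle et al. [1] asked how many joints $N$ lines can form. Write
$$N=\binom M2+t,\quad 0\le t<M,\qquad T(N)=\binom M3+\binom t2 .$$
Take all pairwise intersections of $M$ generic planes, and the intersections of one more generic plane with $t$ of them. These $N$ lines form $T(N)$ joints. By the Kruskal–Katona theorem, $T(N)$ is also the maximum number of triangles in a graph with $N$ edges.

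**Previous results.** Guth and Katz [4] proved the upper bound $O(N^{3/2})$. Yu and Zhao [8] proved the bound $\frac{\sqrt2}{3}N^{3/2}$. They noted [8, §3] that the Kruskal–Katona theorem suggests the exact answer for general $N$.

The best previous bound is due to Chao and Yu [2]: for real $x\ge3$, $\binom x2$ lines form at most $\binom x3$ joints. This settles the case $t=0$, which Guth had conjectured. In general it exceeds $T(N)$ by $t(M-t)/2+O(M)$, which can be about $N/4$. Chao and Yu also characterized equality in their bound, and pointed out that their theorem gives no stability result. Fitch [3] solved a set-theoretic special case of the exact problem, corresponding to projections of generic hyperplane configurations (see [2, §1.5]).

**New results.** Both theorems hold over every field of characteristic zero.

**Theorem 1.** *For all sufficiently large $N$, the maximum number of joints of $N$ lines in three-space is exactly $T(N)$.*

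**Theorem 2.** *For every $\delta>0$ there are $\varepsilon>0$ and $N_0$ with the following property. If $N\ge N_0$ lines in three-space form at least $(1-\varepsilon)\frac{\sqrt2}3N^{3/2}$ joints, then there is a set of at most $(1+\delta)\sqrt{2N}$ planes such that all but $\delta N$ of the lines lie in at least two of them.*

Theorem 1 extends neither to all $N$ nor to higher dimensions. In $\mathbb R^d$, a joint lies on $d$ lines with independent directions. Let $T_d(N)$ be the maximum number of $d$-vertex cliques in a $(d-1)$-uniform hypergraph with $N$ edges.

**Proposition 3.** *Eight lines in $\mathbb R^3$ can form $6>T(8)$ joints. For each $d\ge4$ and infinitely many $N$, some $N$ lines in $\mathbb R^d$ form more than $T_d(N)$ joints.*

*Proof.* Take two skew lines and the six sides of a hexagon whose vertices lie alternately on them. All six vertices are joints, and $T(8)=5$.

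Now suppose $N'$ lines in a hyperplane of $\mathbb R^d$ form $J'>T_{d-1}(N')$ joints within that hyperplane. For large $M$, choose $M$ hyperplanes, with $d-1$ through each of these joints and otherwise generic. Adding their $(d-1)$-wise intersections gives $\binom M{d-1}+N'$ lines with at least $\binom Md+J'$ joints. By Kruskal–Katona, $T_d\big(\binom M{d-1}+N'\big)=\binom Md+T_{d-1}(N')$. Induct on $d$. ∎

**Method.** We follow the strategy of Meir [7] for maximizing subgraph counts given the number of edges. Stability provides an almost complete core, and one then compares the value of an edge outside the core with that of an edge missing from it. Here planes play the role of vertices, and lines that of edges. Sections 2 and 3 prove the required stability theorem, starting from the weights of Yu and Zhao. Sections 4–6 carry out the comparison.

**Conventions.** A finite configuration in characteristic zero is defined over a subfield of $\mathbb C$, so we work in $\mathbb P^3(\mathbb C)$. In Theorem 2 we may discard planes containing fewer than two of the lines, and the remaining planes are defined over the original field.

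We put $k=\sqrt{2N}$ and argue along sequences with $N\to\infty$, passing to subsequences freely. Error terms are uniform over the points, lines and surfaces concerned.

Besides standard algebraic geometry, we use two results.

* **Monge–Salmon–Cayley** (see [6, Theorem 13] and the paragraph before it). If a general point of an irreducible surface lies on a line meeting the surface there with multiplicity at least 4, then the surface is ruled, that is, covered by lines.
* **Guth–Katz** [5], in Kollár's form [6, Theorem 6]. If $K$ lines in $\mathbb C^3$ have at most $q$ in any plane and at most $2q$ in any quadric, they have $O(K^{3/2}+qK)$ intersection points.

If we assume only that every plane and every *smooth* quadric contains at most $q$ of the lines, the number of intersection points is
$$O(K^{3/2}+qK+K^2/q).\tag{1}$$
Indeed, greedily remove the lines of irreducible quadric cones containing more than $q$ remaining lines. At most $K/q$ cones are used. Each contains at most $2K+1$ intersection points, since its own lines meet only at its vertex.

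## 2. Lemmas on surfaces

Write $\operatorname{ord}_p$ and $\operatorname{ord}_\ell$ for the multiplicity of a polynomial or surface at a point $p$ and along a line $\ell$. Both are additive over factors, and $\operatorname{ord}_p\ge\operatorname{ord}_\ell$ when $p\in\ell$.

**Lemma 4.** *Let $G$ be a nonzero polynomial on $\mathbb C^3$.*

*(a) For every line $\ell$, we have $\sum_{p\in\ell}(\operatorname{ord}_pG-\operatorname{ord}_\ell G)\le\deg G$.*

*(b) Take non-coplanar lines $\ell_1,\ell_2,\ell_3$ through $p$ as coordinate axes. If $x^a$ is a monomial of lowest degree in $G$, then $\operatorname{ord}_{\ell_i}G\le\operatorname{ord}_pG-a_i$. Hence $\sum_i\operatorname{ord}_{\ell_i}G\le2\operatorname{ord}_pG$.*

*Proof.* For (a), make $\ell$ the $x$-axis and write $G=\sum g_{ij}(x)y^iz^j$. Some $g_{ij}$ with $i+j=\operatorname{ord}_\ell G$ is nonzero. It vanishes at each $p\in\ell$ to order at least $\operatorname{ord}_pG-\operatorname{ord}_\ell G$. Part (b) is immediate from the definitions. ∎

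The next lemma refines Salmon's flecnode bound for very singular surfaces.

**Lemma 5.** *Let $S$ be an irreducible non-ruled surface of degree $D$ whose general plane section has geometric genus $g$. Then $S$ contains at most $77(D+g)$ lines.*

*Proof.* Choose general affine coordinates $x,y,z$ and a resolution $Y\to S$. The projection $(x,y)$ gives a morphism $Y\to\mathbb P^2$. Let $H$ be the pullback of the line at infinity, and let $V$ be the effective divisor of the Jacobian determinant. Then $H$ is nef, $H^2=D$, and $H\cdot V=2g-2+2D$ by Riemann–Hurwitz.

The vector fields $\partial_x,\partial_y$ are regular on $\mathbb P^2$. By Cramer's rule, their lifts to $Y$ have poles bounded by $V$. So if a rational function has poles bounded by an effective divisor $A$, its derivatives have poles bounded by $2A+V$. Since $z$ has poles bounded by $H$, its second and third derivatives have poles bounded by $4H+3V$ and $8H+7V$ respectively.

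Let $\Phi$ be the resultant of the binary forms $(\xi\partial_x+\eta\partial_y)^2z$ and $(\xi\partial_x+\eta\partial_y)^3z$. Its poles are bounded by
$$3(4H+3V)+2(8H+7V)=28H+23V.$$
By Monge–Salmon–Cayley, $\Phi\ne0$.

Every line of $S$ is the image of an irreducible curve on $Y$, of $H$-degree at least 1. If this curve is not a component of $H+V$, then $x,y$ are local coordinates at its general point. Both forms vanish in the direction of the line, so $\Phi$ vanishes on the curve. Thus all these curves are components of the effective divisor $\operatorname{div}\Phi+29H+24V$. Its $H$-degree is at most $77D+48g$. ∎

**Lemma 6.** *Let $S$ be an irreducible ruled surface other than a plane or smooth quadric. After excluding at most one point and two lines, any distinct lines $\ell_1,\ell_2,\ell_3$ through a point $p\in S$ satisfy $\sum_i\operatorname{ord}_{\ell_i}S\le\operatorname{ord}_pS$.*

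*Proof.* If $S$ is a cone, exclude its vertex. Every other point lies on only one line of $S$.

Otherwise, let $(\ell_\tau)$ be a family of lines covering $S$, parametrized by a smooth irreducible projective curve. The surface $Y=\{(\tau,x):x\in\ell_\tau\}$ is smooth. The map $\pi:Y\to S$ is finite because $S$ is not a cone.

Exclude the lines that meet every $\ell_\tau$. There are at most two. Two intersecting ones would make $S$ a plane or cone, and three skew ones would make it a smooth quadric. Any other line meets $\ell_\tau$ for only finitely many $\tau$. So for a general point $x$ of a non-excluded line $\ell\subset S$, we have $\pi^{-1}(x)=\{(\tau,x):\ell_\tau=\ell\}$.

Compose $\pi$ with a general projection to get a finite map $Y\to\mathbb P^2$. Let $x$ be $p$ or a general point of some $\ell_i\subset S$. The local degrees of this map at the points of $\pi^{-1}(x)$ sum to $(\deg\pi)\operatorname{ord}_xS$. By upper semicontinuity, the local degree at a general point of the fibre over $\tau$ is at most that at $(\tau,p)$, whenever $p\in\ell_\tau$. Summing over all $\tau$ with $\ell_\tau\in\{\ell_1,\ell_2,\ell_3\}$ proves the inequality. ∎

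**Lemma 7.** *There are no five smooth quadrics such that any two share four distinct lines and any three meet transversally at some point.*

*Proof.* Suppose such quadrics have symmetric matrices $A_0=I,A_1,\dots,A_4$, each of determinant 1. The four lines common to two of them form a skew quadrilateral. In suitable coordinates, both equations are therefore combinations of $x_0x_1$ and $x_2x_3$.

Hence, for $i\ne j$, the matrix $A_i^{-1}A_j$ is diagonalizable with eigenvalues $a,a,b,b$, where $a\ne b$ and $\sigma_{ij}:=ab=\pm1$. In particular,
$$A_i^{-1}A_j+\sigma_{ij}A_j^{-1}A_i\in\mathbb CI.$$
Multiplying $A_j$ by $\sqrt{-1}$ if necessary, assume $\sigma_{0j}=1$. Then $A_j^{-1}=c_jI-A_j$ for a scalar $c_j$. For distinct $i,j\ge1$, substitution gives
$$A_iA_j+\sigma_{ij}A_jA_i\in\operatorname{span}(I,A_i,A_j).\tag{2}$$

Let $v$ be a transversal common point of quadrics $0,i,j$, so that $v,A_iv,A_jv$ are independent. If $\sigma_{ij}=1$, then (2) and the identities $A_j^2=c_jA_j-I$ show that the standard bilinear form vanishes on their span. This is impossible for a three-dimensional subspace of $\mathbb C^4$.

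So $\sigma_{ij}=-1$. The matrix in (2) is then both skew-symmetric and symmetric, so $A_i$ and $A_j$ commute. Diagonalize $A_1,\dots,A_4$ simultaneously. Each splits the four coordinates into two pairs, and there are only three such splittings. Hence some $I,A_i,A_j$ are linearly dependent, contradicting transversality. ∎

## 3. Proof of Theorem 2

Suppose $N\to\infty$ lines form at least $(1-o(1))k^3/6$ joints. Work in an affine chart containing all the joints. At each joint $p$, choose three non-coplanar lines as coordinate axes, and write $p\sim\ell$ for these lines. In this section only these incidences are counted.

### Step 1. Weights

This step is a version of the argument in [8]. Consider a connected component of the incidence graph, with $J_1\ge1$ joints and $N_1$ lines, and put $\omega=N_1/(3J_1)$. Given real numbers $\alpha_p$, define $\beta_\ell$ and $b_{p\ell}$ by
$$b_{p\ell}=\max(\alpha_p-\beta_\ell,0),\qquad\sum_{p\sim\ell}b_{p\ell}=1.$$
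They depend continuously on $\alpha$. Put $W_p=\prod_{\ell\sim p}b_{p\ell}$. By the AM–GM inequality,
$$\sum_pW_p^{1/3}\le\frac13\sum_p\sum_{\ell\sim p}b_{p\ell}=J_1\omega.\tag{3}$$

We can choose $\alpha$ so that every $W_p\le\omega^3$. To see this, take a Brouwer fixed point of the map $\alpha_p\mapsto\alpha_p+\omega^3-W_p$, with each coordinate truncated to $[0,J_1]$. Then $W_p\le\omega^3$ when $\alpha_p>0$, and $W_p\ge\omega^3$ when $\alpha_p<J_1$.

If no $\alpha_p$ is $0$, we are done. If none is $J_1$, then (3) makes every $W_p$ equal to $\omega^3$. Otherwise the values of $\alpha$ have a gap longer than 1. By connectivity there are $p,q\sim\ell$ with $\alpha_q>\alpha_p+1$. Since $b_{q\ell}\le1$, we get $W_p=0$, although $\alpha_p<J_1$. This is a contradiction.

**Claim.** *Let $F\ne0$ have degree at most $n$, and let $p$ minimize $\operatorname{ord}_pF-n\alpha_p$. Every lowest-degree monomial $x^a$ of $F$ at $p$ has its exponent in the box $B_p=\{a:a_i\le nb_{p\ell_i}\text{ for }i=1,2,3\}$.*

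Indeed, suppose $a_i>nb_{p\ell}$ for $\ell=\ell_i$. By Lemma 4(b), every $q\sim\ell$ satisfies
$$\operatorname{ord}_qF-\operatorname{ord}_\ell F\ge n(\alpha_q-\alpha_p)+a_i>n(\alpha_q-\beta_\ell).$$
Summing over those $q$ with $b_{q\ell}>0$ contradicts Lemma 4(a).

So the coefficients in the boxes determine $F$. Counting dimensions as $n\to\infty$ gives
$$\tfrac16\le\sum_pW_p\le J_1\omega^3.\tag{4}$$
In particular $J_1/N_1\le\sqrt{2N_1}/3$. Keep only the component with the largest ratio $J_1/N_1$, which is at least $(1-o(1))k/3$. Then
$$N_1=(1-o(1))N,\qquad J_1=(1+o(1))k^3/6,\qquad\omega=(1+o(1))/k.$$

Thus (4) is asymptotically tight, and $W_p=(1-o(1))\omega^3$ for all but $o(k^3)$ joints. So (3) is asymptotically tight too. It follows that all but $o(k^3)$ joints are *good*, meaning that all three of their weights $b_{p\ell}$ are $(1+o(1))/k$. Each line has at most $(1+o(1))k$ good joints.

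### Step 2. A polynomial of almost maximal multiplicity

Let $\eta\to0$ so slowly that $J_1\omega^3-\frac16=o(\eta^4)$ and $\eta J_1\to\infty$. Let $Y$ be the set of $\lceil\eta J_1\rceil$ good joints with the smallest values of $\alpha_p$.

Require the coefficients of $F$ in all boxes $B_p$ to vanish, except in the corners
$$\{a\in B_p:a_i\ge(1-\eta)nb_{p\ell_i}\text{ for all }i\},\qquad p\in Y.$$
We have $\sum_pW_p-\eta^3\sum_{p\in Y}W_p<\frac16$. So for $n$ large in terms of the configuration, there is such an $F\neq0$ of degree at most $n$.

The minimizer $p$ in the Claim must lie in $Y$, and $\operatorname{ord}_pF\ge(3-o(1))n/k$. Every good $q\notin Y$ has $\alpha_q\ge\alpha_p$, so $\operatorname{ord}_qF\ge\operatorname{ord}_pF$. Let $X$ be the set of these joints $q$. Put
$$\mu_p=\tfrac kn\operatorname{ord}_pF,\qquad\mu_\ell=\tfrac kn\operatorname{ord}_\ell F.$$
Then $|X|=(1+o(1))k^3/6$, and $\mu_p\ge3-o(1)$ on $X$.

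We will repeatedly discard $o(k^3)$ joints from $X$, and keep only the lines incident to a remaining joint. Each line has at most $(1+o(1))k$ joints of $X$. Consequently $(1-o(1))k^2/2$ lines always remain, and all but $o(k^2)$ of them have $(1-o(1))k$ joints. We may also discard any $o(k^2)$ lines together with their joints.

### Step 3. A reduced surface

Lemma 4 gives
$$\sum_{p\in X}\mu_p\le\sum_{p\in X}\sum_{\ell\sim p}(\mu_p-\mu_\ell)\le Nk=(3+o(1))|X|.$$
After discarding, we therefore have $\mu_p=3+o(1)$ on $X$. By Lemma 4(a), a line with $(1-o(1))k$ joints has $\mu_\ell\ge2-o(1)$. Discard the other lines. Lemma 4(b) now gives $\mu_\ell=2+o(1)$ for every remaining line.

Factor $F=\prod G_i^{e_i}$ into irreducibles, and put
$$D_i=\deg G_i,\qquad w_i=ke_i/n,\qquad h_i=\sum_\ell\operatorname{ord}_\ell G_i.$$
Then $\sum w_iD_i\le k$. If $h_i>0$, then $G_i$ vanishes at some $p\in X$. By Lemma 4(b), $\operatorname{ord}_\ell G_i<\operatorname{ord}_pG_i$ for some $\ell\sim p$. Hence $w_i\le\mu_p-\mu_\ell=1+o(1)$.

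Let $g_i$ be the geometric genus of a general plane section of $\{G_i=0\}$. Bézout's theorem and the genus formula in that plane give
$$\sum_\ell\operatorname{ord}_\ell G_i\operatorname{ord}_\ell G_j\le D_iD_j\quad(i\ne j),\qquad\sum_\ell\operatorname{ord}_\ell G_i\,(\operatorname{ord}_\ell G_i-1)\le D_i^2-2g_i.\tag{5}$$
Therefore
$$(2+o(1))k^2=\sum_\ell\mu_\ell^2\le k^2+\sum_iw_i^2h_i,\qquad\sum_iw_ih_i=\sum_\ell\mu_\ell=(1+o(1))k^2.$$
Since $w_i\le1+o(1)$ whenever $h_i>0$, there is $\eta'\to0$ such that the factors with $w_i<1-\eta'$ contribute only $o(k^2)$ to $\sum_\ell\mu_\ell$.

Let $R$ be the product of those $G_i$ with $h_i>0$ and $w_i\ge1-\eta'$, each taken once. Then $\deg R\le(1+o(1))k$. After discarding, every line has $\operatorname{ord}_\ell R=2+o(1)$. Multiplicities are integers, so
$$\operatorname{ord}_\ell R=2,\qquad\operatorname{ord}_pR=3$$
for all remaining lines and joints. The second equality uses Lemma 4(b) and $\mu_p=3+o(1)$.

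Thus $\sum_{\ell\sim p}\operatorname{ord}_\ell R=2\operatorname{ord}_pR$. By Lemma 4(b) and additivity,
$$\sum_{\ell\sim p}\operatorname{ord}_\ell S=2\operatorname{ord}_pS\quad\text{for every component $S$ of $R$ and every }p\in X.\tag{6}$$
Summing (5) over the factors of $R$ gives $(1-o(1))k^2\le(\deg R)^2-2\sum g_i$. Hence $\sum g_i=o(k^2)$ over these factors.

### Step 4. Almost all components are planes

By Lemma 5, the non-ruled components of $R$ contain $o(k^2)$ lines in total. Discard these lines. By (6), no remaining joint lies on a non-ruled component.

By (6) and Lemma 6, each ruled component other than a plane or smooth quadric contains $O(k)$ joints of $X$. Discard these $O(k^2)$ joints too.

Now keep only the planes and smooth quadrics in $R$. Each remaining line lies in exactly two components. Each remaining joint lies on exactly three, and they contain the three different pairs of its lines. So they meet transversally there.

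Two components share at most $D_iD_j$ lines, and three have at most $D_iD_jD_l$ transversal common points. The sums of these bounds are at most $(1+o(1))k^2/2$ and $(1+o(1))k^3/6$, and both are asymptotically attained. So all but $o(k^2)$ pairs of quadrics share four lines, and all but $o(k^3)$ triples have a transversal common point.

If there were at least $ck$ quadrics for a fixed $c>0$, five random ones would contradict Lemma 7. So there are $o(k)$ quadrics. Each contains $O(k)$ of the remaining lines, by Bézout's theorem. All other remaining lines lie in two planes of $R$. ∎

## 4. Counting relative to a core

The exact count must allow for quadrics. For example, a smooth quadric and $m-2$ general tangent planes meet pairwise in $\binom m2-1$ lines, and these form $T\big(\binom m2-1\big)$ joints.

A *frame* is a finite set of planes and smooth quadrics, called its *members*. Let $d_A$ be the degree of a member $A$, let $m=\sum_A d_A$, and let $s$ be the number of quadrics.

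Given a set $L$ of $N$ lines, call a line of $L$ *core* if it lies in at least two members, and *extra* otherwise. Let $E$ be the number of extra lines, and write the number of core lines as $\binom m2-\Delta$. Thus
$$N=\binom m2-\Delta+E.$$

Label each core line with one unordered pair $AB$ of members containing it. Let $\Gamma_{AB}$ be the intersection cycle $A\cdot B$ minus the lines labelled $AB$. It is effective. Put $\gamma_{AB}=\deg\Gamma_{AB}$ and $\gamma_A=\sum_{B\ne A}\gamma_{AB}$. Then
$$\Delta=s+\sum_{\{A,B\}}\gamma_{AB}.$$

We use the following terms.

* A *missing curve* is an irreducible component of some $\Gamma_{AB}$. It may also be a core line, but it is never extra.
* A *defect curve* is a missing curve or an extra line.
* A *triangle joint* is a point on three non-coplanar lines labelled $AB,BC,CA$. Other joints are *irregular*.
* A *tangency point* is the intersection of two distinct lines that lie in the same two members.

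A missing curve contained in $A$ is a component of some $\Gamma_{AB}$. Indeed, if it comes from $\Gamma_{BC}$ with $A\ne B,C$, it cannot carry both labels $AB$ and $AC$. So $A$ contains at most $x_A+\gamma_A$ defect curves, where $x_A$ is the number of extra lines in $A$.

At a tangency point, one of the two members is a quadric, and neither of its lines through that point is extra. Hence an extra line contains at most $2s$ tangency points. It also meets the missing curves in at most $\Delta-s$ points.

**Lemma 8.**

*(a) Suppose $p\in A$, and a line through $p$ labelled $BC$ is not in the tangent plane $T_pA$. Then $p$ is a triangle joint or lies on $\Gamma_{AB}$ or $\Gamma_{AC}$.*

*(b) Let $p$ be an irregular joint on exactly one extra line. Either $p$ is a tangency point, or it lies on a missing curve and on at least three members. If the extra line lies in a member $A$, then $p$ lies on some $\Gamma_{AB}$.*

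*(c) All but $O(\Delta+sE)$ irregular joints lie on two distinct defect curves.*

*Proof.* (a) We have $A\ne B,C$. If neither cycle contains $p$, then lines labelled $AB$ and $AC$ pass through $p$. They span $T_pA$, so $p$ is a triangle joint.

(b) At least two core lines pass through $p$. If only two members contain $p$, it is a tangency point. If no missing curve contains $p$, then by (a) all members through $p$ have the same tangent plane there. For two such members, $A\cdot B$ has multiplicity at least 2 at $p$. So two lines labelled $AB$ pass through $p$, and again it is a tangency point. For the last assertion, apply (a) to a line of the joint outside $T_pA$.

(c) By (b), it remains to consider irregular joints $p$ on no extra line. By (a), every member through $p$ contains a missing curve through $p$. Suppose only one missing curve $C$ passes through $p$. Take a core line other than $C$ through $p$, with label $AB$. Then $C\subset A\cap B$, and $p$ is one of the $O(1)$ singular points of the reduced curve $A\cap B$. At most $2\Delta$ pairs $AB$ contain a common missing curve, since each such pair has $\gamma_{AB}>0$ or is the label of that curve. ∎

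**Lemma 9.** *The number of triangle joints is at most $\binom m3-\Delta(m-4)+16\sum_A\gamma_A^2$.*

*Proof.* At a triangle joint of type $ABC$, the line labelled $AB$ is not in $C$. So this type has at most $(d_Ad_B-\gamma_{AB})d_C$ joints, and the two symmetric bounds also hold. Its count is thus at most
$$d_Ad_Bd_C-\gamma_{AB}d_C-\gamma_{BC}d_A-\gamma_{CA}d_B,$$
with 16 added if at least two of these $\gamma$'s are nonzero. There are at most $\sum_A\gamma_A^2$ such triples. Sum over all triples, using $\sum d_Ad_Bd_C=\binom m3-s(m-2)$. ∎

We also need an exact bound. Interpreting binomial coefficients as polynomials, put
$$U(m,\Delta)=\binom m3-\Delta(m-2)+\binom\Delta2=\binom{m-1}3+\binom{m-1-\Delta}2 .$$

**Lemma 10.** *The core lines form at most $U(m,\Delta)$ joints.*

*Proof.* We induct on the number of planes. The empty frame is trivial.

Suppose all members are quadrics, so $m=2s\ge2$. A member contains at most two of any three lines forming a joint. So a joint of core lines lies on at least three members, and each of them fails to contain one of its three lines. A core line has at most $m-4$ incidences with members not containing it. The number of joints is therefore at most
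$$\tfrac13\cdot4\binom s2(m-4)=\frac{m(m-2)(m-4)}6\le\binom{m-1}3\le U(m,\Delta).$$

Otherwise, delete a plane $H$ from the frame. Let $L'$ be the core of the smaller frame, of size $\binom{m-1}2-\Delta'$. The other old core lines form a set $L''$. Each lies in $H$ and in exactly one other member. So $|L''|=a=m-1-\delta$ with $\delta\ge0$, and $\Delta=\Delta'+\delta$. We have
$$U(m,\Delta)-U(m-1,\Delta')=\binom a2+\Delta'(\delta-1).\tag{7}$$
It suffices to bound by (7) the number of *new* joints, those of $L'\cup L''$ that are not joints of $L'$.

Every new joint lies in $H$ and on a line of $L'$ not contained in $H$. So there are at most $|L'|$ of them, which equals (7) if $\delta=0$.

Let $\delta\ge1$. At most $\binom a2$ new joints lie on two lines of $L''$. Call the others *exceptional*. An exceptional joint $p$ lies on exactly one line $\ell''\in L''$, and this line forms a joint with two lines of $L'$. These three lines have at least five containments in members of the smaller frame, so at least three of those members pass through $p$.

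The smaller frame cuts out on $H$ a curve of degree $m-1$. Subtracting $L''$ leaves a curve of degree $\delta$, with multiplicity at least 2 at $p$. So there are no exceptional joints when $\delta=1$.

For $\delta\ge2$, it suffices to show that there are at most $\Delta'$ exceptional joints. Let $A\ne H$ be the member containing $\ell''$. Some line of $L'$ through $p$ is outside $T_pA$. By Lemma 8(a) for the smaller frame, one of its missing curves $C\subset A$ passes through $p$.

The curves $C\not\subset H$ account for at most $\Delta'-s$ points. Suppose instead that $C\subset H$. Then $A\cap H$ contains both $C$ and $\ell''$, which are distinct because $C$ lies in two members of the smaller frame. So $A$ is a quadric tangent to $H$ at $p$. This accounts for at most $s$ further points. ∎

Direct calculation shows that, when $|E-\Delta|\le m-1$,
$$T(N)-U(m,\Delta)=\binom E2+\min(E,\Delta)\,\big(m-1-\max(E,\Delta)\big).\tag{8}$$

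## 5. The defects concentrate in one plane

**Proposition 11.** *Suppose $N\to\infty$ lines form at least $T(N)$ joints. Along a subsequence there are frames with $m=(1+o(1))k$ and $s=o(k)$ satisfying one of the following, with $\tau$ constant:*

* *(I) $\Delta+E=o(k)$.*
* *(II) $\Delta=o(k)$ and $E=(\tau+o(1))m$, where $0<\tau<1$.*
* *(III) $E=o(k)$ and $\Delta=(\tau+o(1))m$, where $0<\tau\le\frac12$.*

*In (II) and (III) there is a plane $\Pi$, not a member, such that the defect curves not contained in $\Pi$ have total degree $o(k)$.*

We begin with a numerical lemma. Let $\|x\|$ be the distance from $x$ to the nearest integer, and put
$$\varphi(x)=\tfrac12\|x\|(1-\|x\|).$$
Then $\varphi\le\frac18$, and $\varphi(x)<|x|/2$ for $x\ne0$. Also $\varphi(x-y)\le\varphi(x)+\varphi(y)$, strictly unless $x$ or $y$ is an integer.

**Lemma 12.** *Let $e\in\{1,2\}$ and $u,v,y\ge0$, with $v+2y\le e$. Put $z=v+y$, $n=u+z$ and $f(x)=x(e-x)/(2e)$. Suppose that*
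$$\lambda\ge\max\Big\{f(n),\ \ \frac{n-e}2,\ \ \frac u4,\ \ f(v)+f(y)+\frac u4\max(1-2z,0)\Big\}.\tag{9}$$
*Put $\kappa=u+y+\min(v,e-v)$. Then $\lambda\ge\kappa/8$ and $\lambda\ge\varphi(u+v-y)$. If the last inequality is an equality and $\kappa>0$, then $e=1$, and either $y=0<u+v<1$ or $u=v=0<y\le\frac12$.*

*Proof.* On $[0,e]$ we have $f(x)\ge\min(x,e-x)/4$. Averaging the last two bounds in (9) gives $\lambda\ge\kappa/8$. Also $f\ge\varphi$ on $[0,e]$, strictly in the interior when $e=2$. There are four cases.

*Case 1: $n\le\frac12$.* Here $\lambda\ge f(n)\ge\varphi(n)\ge\varphi(u+v-y)$. Equality with $n>0$ requires $e=1$, and either $y=0$ or $u=v=0$.

*Case 2: $u+v\ge e$.* Here $\lambda\ge(n-e)/2\ge|u+v-y-e|/2\ge\varphi(u+v-y)$. Equality forces $\lambda=0$, and so $\kappa=0$.

*Case 3: $u+v<e$ and $v\ge e/2$.* Here
$$\lambda\ge f(u+v)+f(y)\ge\varphi(u+v)+\varphi(y)\ge\varphi(u+v-y).$$
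Equality requires $e=1$ and $y=0$.

*Case 4: $u+v<e$, $v<e/2$ and $n>\frac12$.* We show that the inequality is strict.

If $e=2$ and $\lambda\le\frac18$, then (9) gives $u\le\frac12$ and $v,y<0.3$. But then $\frac12<n<1.1$, so $f(n)>\frac18$, a contradiction.

If $e=1$ and $z<\frac12$, then $u>\frac12-z$. Hence $\lambda>f(z)+\frac12(\frac12-z)^2=\frac18$.

If $e=1$ and $z\ge\frac12$, then $\lambda\ge f(v)+f(y)\ge z/4\ge\frac18$. Equality requires $v=0$ and $y=\frac12$. In that event $0<u<1$, so $\varphi(u-\frac12)<\frac18$. ∎

*Proof of Proposition 11.*

**Choosing a frame.** Choose a frame $\mathcal R_0$ minimizing $K=\Delta+E$. Theorem 2 supplies a frame $\mathcal P$ of $(1+o(1))k$ planes with $\Delta+E=o(k^2)$. So $K=o(k^2)$, and $\mathcal R_0$ has total degree $(1+o(1))k$.

All but $o(k^2)$ lines are core for both frames. Counting their labels in $\mathcal P$ shows that all but $o(k)$ planes of $\mathcal P$ contain more than $0.6k$ core lines of $\mathcal R_0$. By Bézout's theorem, such a plane belongs to $\mathcal R_0$. Hence the number $s_0$ of quadrics in $\mathcal R_0$ is $o(k)$.

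If $K=o(k)$ along a subsequence, we have (I). So assume $K\ge ck$ for a fixed $c>0$. Choose $\theta\to0$ so slowly that $K=o(\theta^2k^2)$ and $s_0=o(\theta k)$.

Form a set $\mathcal Z$ of surfaces as follows. Start with all members satisfying $x_A+\gamma_A\ge\theta k$. Then repeatedly add any plane or smooth quadric containing at least $\theta k$ defect lines that lie in no surface chosen so far. With $r=|\mathcal Z|$, we have
$$r\le\frac{3K}{\theta k},\qquad r=o(\theta k),\qquad r^2=o(K).$$

From now on use the frame $\mathcal R=\mathcal R_0\setminus\mathcal Z$, keeping old labels where possible. Each surviving $\Gamma_{AB}$ can only shrink. Every new extra line is an old core line in a deleted member, so each $x_A$ increases by at most $4r$. Therefore
$$\Delta\le K,\qquad E=O(K/\theta),\qquad\sum_A(x_A+\gamma_A)^2=O(\theta kK+r^2k)=o(kK).\tag{10}$$
By Lemma 9, there are at most $\binom m3-\Delta m+o(kK)$ triangle joints.

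**Irregular joints.** Discard the following classes in order. Each has size $o(kK)$.

1. Those on fewer than two defect curves. Use Lemma 8(c).
2. Those where a defect curve meets a surface not containing it, the surface being in $\mathcal Z$ or a quadric member. There are $O((r+s)(\Delta+E))$ of these.
3. Those on a quadric member. Each now lies on two defect curves within that member, so (10) applies.
4. Those on no surface of $\mathcal Z$. Each now lies on two defect lines of $\mathcal R_0$ contained in no surface of $\mathcal Z$. Use (1) with $q=\theta k$.
5. Those on exactly one extra line, where that line lies in a member $A$. Such a joint now lies on some $Z\in\mathcal Z$, and $A$ is a plane. By Lemma 8(b), it is the intersection of two distinct lines of $A\cap Z$. So there are at most $rm$ of these.

Assign each remaining irregular joint to a surface $Z\in\mathcal Z$ containing it. At least two defect curves pass through the joint, and all of them are lines in $Z$. All members through the joint are planes.

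Fix $Z$, of degree $e$, and suppose $\psi m^2$ joints are assigned to it. Suppose $Z$ contains

* $um$ extra lines lying in no member, called $u$-lines;
* $vm$ extra lines lying in one member, called $v$-lines;
* $ym$ distinct missing lines.

Bézout's theorem gives $v+2y\le e$. We claim that, in the notation of Lemma 12, $\lambda=n/2-\psi$ satisfies (9).

Counting intersecting pairs of lines in $Z$ gives $\psi\le n^2/(2e)$, which is the first bound. Each assigned joint lies on a line of $L$ not contained in $Z$, and this line must be core. So $\psi m^2\le e\binom m2$, giving the second bound.

Consider the two planes labelling this core line. Neither contains a $u$-line, and they do not both contain any given line of $Z$. Hence a $u$-line contains at most $m/2$ assigned joints, and any line of $Z$ contains at most $m$. Thus $2\psi\le u/2+z$, giving the third bound.

Finally, an assigned joint on no $u$-line lies on two $v$-lines or on two missing lines, because class 5 was discarded. There are at most $(v^2+y^2)m^2/(2e)$ such joints. Suppose $Wm^2$ assigned joints lie on $u$-lines. At most $uzm^2$ of them lie on exactly one $u$-line. So $W\le u/2$ and $2W\le u/2+uz$, giving the fourth bound.

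**Comparison with $T(N)$.** Two surfaces of $\mathcal Z$ share at most four lines, and $r^2=o(K)$. Hence
$$\frac Em=\sum_Z(u_Z+v_Z)+\rho_1+o(K/k),\qquad\frac\Delta m=\sum_Zy_Z+\rho_2+o(K/k),\tag{11}$$
with $\rho_1,\rho_2\ge0$. Here $\rho_1m$ counts the extra lines in no surface of $\mathcal Z$. Put $\rho=\rho_1+\rho_2$ and $\nu=E-\Delta$.

Write $M=m+j$. Then $\nu=jm+\binom j2+t$ and $|j|=O(1+|\nu|/m)$. Expanding $\binom{m+j}3+\binom t2$ gives
$$T(N)=\binom m3+\frac{\nu m}2-m^2\varphi(\nu/m)+O(m+\nu^2/m).$$
The error is $o(kK)$ by (10). The number of joints is at most $\binom m3-\Delta m+m^2\sum_Z\psi_Z+o(kK)$, and by assumption it is at least $T(N)$. Therefore
$$\sum_Z\lambda_Z+\frac\rho2\le\varphi(\nu/m)+o(K/k).\tag{12}$$

Suppose we add a subset $\mathcal Y\subset\mathcal Z$ to the frame. The $v$-lines of its surfaces become core, and $\Delta$ increases by at most $m\sum_{Z\in\mathcal Y}(e_Z-v_Z)+O(r^2)$. Take $\mathcal Y=\{Z:v_Z>e_Z/2\}$. The minimality of $K$, Lemma 12 and (12) give
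$$K\le m\Big(\sum_Z\kappa_Z+\rho\Big)+o(K)\le m+o(K).\tag{13}$$
So $K=O(k)$, and the errors in (11) and (12) are $o(1)$.

**Only one surface matters.** Put
$$a_Z=\|u_Z+v_Z-y_Z\|,\qquad S=\sum_Za_Z+\rho,\qquad a^*=\max_Za_Z,$$
with $a^*=0$ if $\mathcal Z$ is empty. By (11), $\|\nu/m\|\le S+o(1)$. Lemma 12 and (12) now give
$$\tfrac12S(1-a^*)\le\varphi\big(\min(S,\tfrac12)\big)+o(1).$$
Since $a^*\le\min(S,\frac12)$, this forces $S-a^*=o(1)$. In particular $\rho=o(1)$, so $\mathcal Z$ is nonempty by (13).

Let $\Pi\in\mathcal Z$ attain $a^*$. Then $\varphi(\nu/m)=\varphi(a^*)+o(1)$, so (12) and Lemma 12 yield
$$\sum_{Z\ne\Pi}\kappa_Z+\rho=o(1),\qquad\lambda_\Pi=\varphi(u_\Pi+v_\Pi-y_\Pi)+o(1).$$
Pass to a subsequence on which the parameters of $\Pi$ converge. Their limit has $\kappa>0$, by (13) and $K\ge ck$. So it is one of the two equality cases in Lemma 12, and $\Pi$ is a plane.

Add to $\mathcal R$ every $Z\ne\Pi$ with $v_Z>e_Z/2$, keeping existing labels. The resulting frame has $o(k)$ extra lines outside $\Pi$, and $(u_\Pi+v_\Pi)m+o(k)$ inside $\Pi$. Its value of $\Delta$ is at most $y_\Pi m+o(k)$, and the $y_\Pi m$ missing lines in $\Pi$ remain missing. The two equality cases give (II) and (III). ∎

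## 6. Proof of Theorem 1

The lower bound is the construction in Section 1. Suppose the upper bound fails for infinitely many $M$. For each such $M$, take a counterexample $L$ with $t$ as small as possible. Since $T(N)-T(N-1)=t-1$ for $t\ge1$, deleting any line destroys at least $t$ joints.

Take the frames given by Proposition 11. Deleting an extra line destroys no triangle joint, so
$$\text{every extra line contains at least $t$ irregular joints.}\tag{14}$$
Let $J^+$ count the joints of $L$ that are not joints of the core lines. Each is irregular and lies on an extra line. By Lemma 10 and (8), we reach a contradiction once we prove
$$J^+\le\binom E2+\min(E,\Delta)\big(m-1-\max(E,\Delta)\big).\tag{15}$$

**Case (I).** By Lemma 8(b), an extra line contains at most $2s+(\Delta-s)\le2\Delta$ irregular joints lying on no other extra line. So $J^+\le\binom E2+2E\Delta$. This implies (15), since $E+\Delta=o(m)$.

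In the other two cases $t$ is of order $k$. It equals $E-\Delta$ in (II) and $m-1-\Delta+E$ in (III). An extra line not contained in $\Pi$ meets the other defect curves in $o(k)$ points, and contains $o(k)$ tangency points. By Lemma 8(b), it would violate (14). Hence **all extra lines lie in $\Pi$.**

For an extra line $\ell$, let $a_\ell$ count its joints that lie on another extra line. Let $b_\ell$ count its other irregular joints, excluding tangency points. Lemma 8(b) gives
$$a_\ell\le E-1,\qquad b_\ell\le\Delta-s,$$
and every joint counted by $b_\ell$ lies on at least three members.

**Case (III).** Here $t\ge(\frac12-o(1))m$. If $\ell$ lies in no member, then $b_\ell\le m/3$. If $\ell$ lies in a member $A$, the joints counted by $b_\ell$ lie on missing curves in $A$. At most one of these curves lies in $\Pi$, and the others have total degree $o(k)$. So $b_\ell=o(k)$.

In both situations $\ell$ has at most $a_\ell+b_\ell+2s\le m/3+o(k)$ irregular joints, contrary to (14). Therefore $E=0$, and (15) holds.

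**Case (II).** We first show that $\Pi$ contains at most $s\cdot o(k)$ tangency points.

If $q$ planes of the frame share a point, their $\binom q3$ triples give at most one triangle joint in total. By Lemma 8(c), there are $O(k^2)$ irregular joints. So
$$\binom m3\le T(N)\le\binom m3-\binom q3+O(k^2),$$
and $q=o(k)$. Every plane tangent to a given quadric at a point of $\Pi$ passes through the pole of $\Pi$ with respect to that quadric. Thus plane–quadric pairs give at most $s\cdot o(k)$ tangency points on $\Pi$. Pairs of quadrics give $O(s^2)=s\cdot o(k)$ more.

It follows that
$$J^+\le\sum_{\ell\text{ extra}}\Big(\frac{a_\ell}2+b_\ell\Big)+s\cdot o(k).\tag{16}$$
The right side is at most $\binom E2+E(\Delta-s)+s\cdot o(k)\le\binom E2+E\Delta$. This proves (15) if $\Delta=0$ or $2E\le m-1$.

It remains to treat $\Delta\ge1$ and $E\ge m/2$. If $\ell$ lies in a member $A$, then $b_\ell\le\gamma_A$ by Lemma 8(b). A member contains at most two lines of $\Pi$, so these $b_\ell$ sum to at most $4\Delta$.

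Now let $\ell$ lie in no member. Every joint on $\ell$ lies on a line of $L$ outside $\Pi$, which is core. So the joint lies on at least two members. Bézout's theorem gives $2a_\ell+3b_\ell\le m$, and hence
$$\frac{a_\ell}2+b_\ell\le\frac{m+b_\ell}4\le\frac{m+\Delta}4.$$

If $E\ge0.55m$, this is at most $(E-1)/2$. Then (16) gives $J^+\le\binom E2+\Delta\cdot o(k)$, which implies (15) because $\tau<1$.

If $m/2\le E<0.55m$, then
$$\frac{m+\Delta}4\le\frac{E-1}2+\frac{\Delta+2}4\le\frac{E-1}2+\frac{3\Delta}4 .$$
So (16) gives
$$J^+\le\binom E2+\Big(\frac34E+o(k)\Big)\Delta\le\binom E2+0.42\,m\Delta.$$
Since $m-1-E\ge0.45m-1$, this again implies (15).

Every case gives a contradiction, and Theorem 1 follows. ∎

The proof gives no explicit threshold for $N$. It leaves open the case of positive characteristic, and stability in dimensions $d\ge4$.
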